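\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{lemma}{section}
\numberwithin{claim}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{[\![\,#1\,]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Stability and refined asymptotics of internal solitary waves\\ in a stratified channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
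\maketitle

\begin{abstract}
This paper concerns the inviscid Boussinesq equations for a continuously stratified fluid in a channel. Their solitary waves have been known since the 1960s, but the stability of these waves was open, even at the spectral level.

Our first result is that the internal solitary waves of small amplitude in the KdV regime are linearly stable in the energy space, under three dimensional perturbations.

The main result is nonlinear. The waves are orbitally and asymptotically stable in the energy space, among all weak solutions which satisfy the local energy inequality and whose velocity stays below a fixed fraction of the long wave speed. This fraction does not depend on the amplitude, no derivative of the solution is assumed to be bounded, and the perturbation may carry a fixed fraction of the energy of the wave. If the initial energy density has a finite moment of order $n>1$ ahead of the wave, the shift of the wave converges.

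The proof rests on monotonicity formulas for the remainder, an idea introduced by Martel and Merle for the gKdV equations.
\end{abstract}

\section{Introduction}
In the Boussinesq approximation, an ideal stratified fluid under a rigid lid obeys
\begin{equation}\label{bous}
\pa_t u+\dv (u\otimes u)+\nabla p=-s\,\mathbf e_3,\qquad \pa_t s+\dv (su)=N^2(z)u_3,\qquad \dv u=0,
\end{equation}
for $(x,y,z)\in\Sigma=\R\times(\R/L\mathbb Z)\times(0,1)$, with $u_3=0$ at $z=0,1$. Here $B(z)$ is the buoyancy at rest, $N^2=B'$, and $B(z)-s$ is the buoyancy of the moving fluid. The width $L>0$ is arbitrary. Two dimensional flows are a special case, and so are, by reflection, flows between two vertical walls. We assume that $B$ is smooth and $B'>0$ on $[0,1]$. We extend it to a smooth function on $\R$ with $B'>0$, affine near $\pm\infty$. Integrals in $y$ are normalized as averages, and $\av{f}(x)=\iint f\,dy\,dz$.

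Choose the unit of time so that the speed of the fastest long linear wave is $1$. This means that there is $\varphi>0$ on $(0,1)$ with
\begin{equation}\label{mode}
-\varphi''=N^2\varphi,\quad \varphi(0)=\varphi(1)=0,\quad \int_0^1(\varphi')^2=\int_0^1N^2\varphi^2=1 .
\end{equation}
Set $\mu=\int_0^1\varphi^2$. Our only other assumption is the usual one which leads to the KdV regime:
\begin{equation}\label{gamma}
\gamma:=\frac{3}{2\mu}\int_0^1(\varphi')^3=-\frac1\mu\int_0^1B''\varphi^3\neq0 .
\end{equation}
It holds for instance when $N^2$ is strictly monotone.

Define the vertical displacement $\xi=\xi(z,s)$ by $B(z-\xi)=B(z)-s$. The available potential energy (see \cite{HM}) and the energy density are
$$A(z,s)=\int_{z-\xi}^z\big(B(z')-B(z-\xi)\big)dz',\qquad E=\tfrac12|u|^2+A(z,s).$$
Since $\pa_sA=\xi$, the function $\pa_s^2A=1/N^2(z-\xi)$ lies between two positive constants. Smooth solutions satisfy $\pa_tE+\dv((E+p)u)=0$.

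We call $V=(u,s)$ an \emph{admissible solution} on $[0,T)$ if $u,s,p\in C([0,T);L^2(\Sigma))$, $u$ is bounded, \eqref{bous} holds weakly, and
\begin{equation}\label{adm}
\pa_t\av{E}+\pa_x\av{(E+p)u_1}\le0\quad\text{in }\mathcal D'((0,T)\times\R).
\end{equation}
As usual, scalar test functions need not vanish on $\pa\Sigma$, and test fields are tangent to $\pa\Sigma$. Classical solutions in $C([0,T);H^3)$ with bounded velocity are admissible, with $p$ normalized by $\av{p+u_1^2}=0$.

If $\xi_c(x,z)$ is a decaying solution of the Dubreil-Jacotin--Long equation
\begin{equation}\label{djl}
c^2\Delta\xi_c+N^2(z-\xi_c)\,\xi_c=0,\qquad \xi_c=0\ \text{ at } z=0,1,
\end{equation}
then $W_c(x-ct,z)$ solves \eqref{bous} with pressure $P_c$, where $W_c=(U_c,S_c)$ and
$$U_c=c\,(\pa_z\xi_c,0,-\pa_x\xi_c),\quad S_c=B(z)-B(z-\xi_c),\quad P_c=cU_{c,1}-E(W_c).$$
Such a solution is an \emph{internal solitary wave}. For $\ep>0$ small there is one with
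$$c=c(\ep)=(1-\mu\ep^2)^{-\frac12},\qquad \xi_c=Q_\ep(x)\varphi(z)+O(\ep^4),$$
where $Q_\ep(x)=\gamma^{-1}\ep^2Q(\ep x)$ and $Q(X)=\frac32\sech^2(X/2)$. These are the waves studied here (see Claim \ref{PROF}). Their size is $\ep^2$ in $L^\infty$ and $\ep^{3/2}$ in $L^2$. The formal theory is due to Benjamin \cite{Benjamin} and Benney \cite{Benney}. For existence theorems, including large waves, see \cite{TK,Kirch,BBT,Amick}.

The only stability result that we use is the following one on the KdV equation. Let $\tilde Q=2Q+XQ'$.

\smallskip
\noindent\textbf{Linear stability of the KdV soliton (Pego and Weinstein \cite{PW})}\quad\textit{Let $0<a<1/\sqrt3$. The operator $\cA_0=\pa_X(-\pa_X^2+1-2Q)$ generates a $C_0$ semigroup on $L^2_a=e^{-aX}L^2(\R)$. Zero is an isolated eigenvalue, its spectral projection $\Pi$ has range $\mathrm{span}(Q',\tilde Q)$, and for some $K,k>0$,}
\begin{equation}\label{PW}
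\|e^{\tau\cA_0}(1-\Pi)\|_{L^2_a\to L^2_a}\le Ke^{-k\tau},\qquad \tau\ge0 .
\end{equation}

\subsection{Stability of internal solitary waves}
Translations always act on $x$, and $\|\cdot\|$ is the $L^2$ norm.

\begin{theorem}\label{TH1}
There exist $\kappa,\ep_0,\delta_0,K>0$, depending only on $B$ and $L$, with the following property. Let $0<\ep<\ep_0$, $0<\delta<\delta_0$ and $c_0=c(\ep)$. Let $V=(u,s)$ be an admissible solution on $[0,T)$, $T\le+\infty$, such that
\begin{equation}\label{hyp}
\|V(0)-W_{c_0}\|\le\delta\ep^{\frac32},\qquad \|u\|_{L^\infty([0,T)\times\Sigma)}\le\kappa .
\end{equation}
\begin{enumerate}
\item Orbital stability. There is a $C^1$ function $\rho$ such that
\begin{equation}\label{orb}
\sup_{0\le t<T}\|V(t)-W_{c_0}(\cdot-\rho(t))\|\le K\delta\ep^{\frac32}.
\end{equation}
\item Asymptotic stability. If $T=+\infty$, there is $c^+$ with $|c^+-c_0|\le K\delta\ep^2$ such that $\rho'(t)\to c^+$ and
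\begin{equation}\label{asy}
\|V(t)-W_{c^+}(\cdot-\rho(t))\|_{L^2(x>\frac{1+c_0}2t)}\to0\quad\text{as } t\to+\infty .
\end{equation}
\end{enumerate}
\end{theorem}

\noindent\emph{Remark.} Theorem \ref{TH1} is conditional: we prove neither global existence nor the propagation of the bound on $u$. The condition is however mild. Since $\kappa$ does not depend on $\ep$, the solution cannot leave the neighborhood \eqref{orb} unless the velocity somewhere becomes about $\ep^{-2}$ times that of the wave. Nothing is asked of the vorticity or of the density gradient, which are known to grow in inviscid Boussinesq flows (see \cite{KPY}). Overturning and mixing are allowed.

\medskip
The linear version has no condition. Let $\cL$ be the linearization of \eqref{bous} at $W_{c_0}$ in the frame of the wave. It acts on the space $\mathcal X$ of pairs $(v,r)\in L^2(\Sigma)^4$ with $v$ divergence free and tangent to $\pa\Sigma$.

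\begin{theorem}\label{TH2}
Let $0<\ep<\ep_0$. For any $w_0\in\mathcal X$, there are a constant $c_1$ and a function $\rho_1$ such that $e^{t\cL}w_0=w(t)-\rho_1(t)\pa_xW_{c_0}+c_1\pa_cW_{c_0}$, with
$$\sup_{t\ge0}\|w(t)\|^2+\ep^3\int_0^{+\infty}\!\!\int e^{-\ep|x|}|w|^2\le K\|w_0\|^2 .$$
Moreover $\|e^{t\cL}\|_{\mathcal X\to\mathcal X}\le K(1+\ep^3|t|)$ for all $t\in\R$. In particular, the spectrum of $\cL$ lies on the imaginary axis.
\end{theorem}

To our knowledge, both theorems are new even for two dimensional perturbations. The closest work is that of Klaiber \cite{Klaiber} on the two dimensional stratified Euler equations. He defines Evans functions for finite dimensional truncations of the eigenvalue problem, and shows that for small waves they have no unstable zero near the origin. The variational method (see \cite{We}) does not apply, because the energy-momentum functional is indefinite in infinitely many directions.

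The same obstruction occurs for other supersonic waves, and it is usually met by a spectral analysis in exponentially weighted spaces, after \cite{PW}. This gave linear stability of surface solitary waves (Pego and Sun \cite{PS}, Rousset and Sun \cite{RS}). It gave nonlinear stability for FPU lattices (Friesecke and Pego \cite{FP}, and Mizumachi \cite{Mi} in the energy space) and for the Benney--Luke equation \cite{MPQ}. For the Euler--Poisson system, Bae, Cuccagna and Maeda \cite{BCM} prove asymptotic stability, assuming that the solution stays $H^1$ close to the wave for all time. In Theorem \ref{TH1}, closeness is a conclusion. We do not treat large waves, nor the equations without the Boussinesq approximation.

\subsection{Refined asymptotics}
Decay of the data ahead of the wave gives a rate of convergence, and a limit for the shift.

\begin{theorem}\label{TH3}
In Theorem \ref{TH1}, let $T=+\infty$ and suppose that $\int_{x>0}x^n|V(0)|^2<+\infty$ for some $n>0$. Then
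$$\int_{x>\rho(t)}|V(t)-W_{c^+}(\cdot-\rho(t))|^2=O(t^{-n}).$$
If $n>1$, then $\rho'-c^+\in L^1(0,+\infty)$, and so $\rho(t)-c^+t$ has a finite limit.
\end{theorem}

For the subcritical gKdV equations, Martel and Merle \cite{MM} proved the convergence of the shift when $n=2$. Their key idea is to write monotonicity formulas for the remainder instead of the solution. The error is then quadratic in the remainder, localized on the soliton, and exponentially small in the distance from the soliton to the weight. They combine this with a time integrated local estimate, which comes from orbital stability and a virial identity.

All three theorems rest on this idea. As neither orbital stability nor a virial identity is at hand, we reverse the order: monotonicity gives the integrated estimate, and orbital stability follows.

$\bullet$ The remainder is measured by the relative energy of Dafermos \cite{Da} and DiPerna \cite{DiP}, which requires no regularity.

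$\bullet$ The main new point is Lemma \ref{FLUX}. The good term in the monotonicity formula is larger by a factor $\ep^{-2}$ on every component of the remainder except one, the long right-going wave in the first vertical mode. This gain absorbs the cubic terms under the sole bound $|u|\le\kappa$. It also shows that the exceptional component solves the linearized KdV equation, up to errors which are small in $L^2$ of time on arbitrarily long intervals. No spectral analysis of $\cL$ is needed.

$\bullet$ We apply \eqref{PW} after a cut-off ahead of the wave, and control the commutator by monotonicity. A similar use of cut-offs and virial inequalities is made in \cite{BCM}, and the combination of weighted semigroup bounds with monotonicity goes back to \cite{Mi}.

\medskip
Section 2 contains the proofs of the first part of Theorem \ref{TH1} and of Theorem \ref{TH2}. Section 3 treats the second part of Theorem \ref{TH1} and Theorem \ref{TH3}. The computations are collected in two appendices.

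\section{Stability for large time of internal solitary waves}
In this section and in the appendices, $K$ and $k$ are positive constants depending only on $B$ and $L$. We start with the profiles (see Appendix A.1).

\begin{claim}[Profiles]\label{PROF}
For $\ep$ small and $c=c(\ep)$, \eqref{djl} has a solution $\xi_c$, even in $x$ and smooth in $\ep$, such that for $i,j\le3$ and $l\le2$,
$$|\pa_x^i\pa_z^j(\ep\pa_\ep)^l(\xi_c-Q_\ep\varphi)|\le K\ep^{4+i}e^{-\frac23\ep|x|}.$$
\end{claim}

From now on $\ep$ and $c_0=c(\ep)$ are fixed, and $\nu>0$ is a small constant to be chosen. Set
$$\theta=e^{-\frac12\ep|x|},\qquad (g_0,g_1,g_2)=\ep^{\frac12}(Q,Q',\tilde Q)(\ep x).$$
Since $\ep\pa_\ep c=\mu\ep^2c^3$, Claim \ref{PROF} gives, for $|c-c_0|\le\nu\ep^2$ and $i,j\le3$,
\begin{equation}\label{prof}
\ep^{-2}|\pa_x^i\pa_z^j(\xi_c-Q_\ep\varphi)|+\Big|\pa_x^i\pa_z^j\Big(\pa_c\xi_c-\frac{\tilde Q(\ep x)\varphi}{\gamma\mu}\Big)\Big|\le K(\ep+\nu)\ep^i\theta .
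\end{equation}
The gradient of $E$ at $W_c$ is $W_c^*=(U_c,\xi_c)$. Thus $H(c)=\int E(W_c)$ satisfies
\begin{equation}\label{Hprime}
H'(c)=\int W_c^*\cdot\pa_cW_c=\ep\Big(\frac3{\gamma^2\mu}\int Q^2+O(\ep+\nu)\Big)\ge k\ep .
\end{equation}

A long right-going wave in the first mode is a function of $x$ times $\Psi=(\varphi',0,0,N^2\varphi)$. For $w=(v,r)\in\mathcal X$, we define
\begin{equation}\label{defl}
\alpha=\av{v_1\varphi'},\qquad h=w-\alpha\Psi,\qquad \ell=\ell[w]=\tfrac12\big(\av{v_1\varphi'}+\av{r\varphi}+\pa_x\av{v_3\varphi}\big).
\end{equation}
Note that $v_2$ and $v_3$ are components of $h$. By \eqref{mode} and $\dv v=0$,
\begin{equation}\label{alpha}
\ell=\alpha+\ell[h],\qquad \pa_x\alpha=\av{v_3\varphi''}.
\end{equation}

\begin{claim}[Modulation]\label{MOD}
Let $\ep,\delta$ be small, $V\in\mathcal X$ and $\|V-W_{c_0}(\cdot-x_0)\|\le\delta\ep^{3/2}$. There is a pair $(c,\rho)$ such that $w=V(\cdot+\rho)-W_c$ satisfies
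\begin{equation}\label{orth}
\int W_c^*\cdot w=\int g_1\,\ell[w]=0
\end{equation}
and $\ep^{-3/2}\|w\|+\ep^{-2}|c-c_0|+\ep|\rho-x_0|\le K\delta$. It is the only solution of \eqref{orth} with $\ep^{-2}|c-c_0|+\ep|\rho-x_0|\le k$. Along an admissible solution, it is $C^1$ in time.
\end{claim}
The proof is in Appendix A.2.

Let $a\in(0,\frac1{16}]$ be the constant of Lemma \ref{FLUX} below. For $\beta\in\{2a,4a\}$ and $R\in\R$, set
$$\omega_{\beta,R}=\sech^{\frac12}(\beta(\ep x-R)),\qquad \cN_{\beta,R}^2=\|\omega_{\beta,R}w\|^2+\ep^{-2}\|\omega_{\beta,R}h\|^2 ,$$
and abbreviate $\omega_0=\omega_{4a,0}$, $\cN=\cN_{4a,0}$. For functions of $x$ we use the norms $\|f\|_j=\|(1-\ep^{-2}\pa_x^2)^{j/2}f\|$. By \eqref{alpha} and the Sobolev inequality, for $\omega=\omega_{\beta,R}$,
\begin{equation}\label{basic}
\ep^{-\frac12}\|\omega\alpha\|_{L^\infty}+\|\omega\alpha\|_1+\ep^{-1}\|\omega(\ell-\alpha)\|_{-1}\le K\cN_{\beta,R},\qquad \|\omega\ell\|_{-1}\le K\|\omega w\|.
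\end{equation}

\medskip
\noindent\emph{Proof of Theorem \ref{TH1}, part 1.}
Take $\delta_0\ll\nu$, and decompose $V(t)$ by Claim \ref{MOD}, starting from $t=0$. Let $[0,t^*)\subset[0,T)$ be the largest interval on which this decomposition persists with
\begin{equation}\label{boot}
\ep^{-\frac32}\|w(t)\|+\ep^{-2}|c(t)-c_0|\le\nu,\qquad \int_0^t\cN^2\le1 .
\end{equation}
We work on $[0,t^*)$ in the frame $x\mapsto x+\rho(t)$, and we omit the index $c(t)$ in $U,S,P,W,W^*$. With $q=p-P$ and $\cM=(\rho'-c)\pa_x-c'\pa_c$, the remainder $w=(v,r)$ satisfies
\begin{equation}\label{eqw}
\begin{aligned}
\pa_tv-\rho'\pa_xv+\dv\Gamma+\nabla q&=-r\mathbf e_3+\cM U,&\Gamma&=U\otimes v+v\otimes U+v\otimes v,\\
\pa_tr-\rho'\pa_xr+\dv\Theta&=N^2v_3+\cM S,&\Theta&=rU+Sv+rv .
\end{aligned}
\end{equation}
We normalize the modulation terms by
$$m_1=\frac{\rho'-c}{\gamma\ep^{1/2}},\qquad m_2=-\frac{c'}{\gamma\mu\ep^{7/2}},\qquad m=|m_1|+|m_2| .$$
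The relative energy is $\fe=E(W+w)-E(W)-W^*\cdot w$. It satisfies $k|w|^2\le\fe\le K|w|^2$. The next three lemmas are proved in Appendices A.3, B.1 and B.2.

\begin{lemma}[Relative energy]\label{REL}
Let $\cG=w\cdot(\cM-v\cdot\nabla)W^*$. Then
\begin{equation}\label{rel}
\pa_t\av{\fe}+\pa_x\av{(u_1-\rho')\fe+qv_1}\le\av{\cG},\qquad H'(c)\,c'=-\int\cG ,
\end{equation}
\begin{equation}\label{source}
\int e^{\frac14\ep|x|}|\cG|\le K\ep^3(\cN+m)\|\omega_0w\| .
\end{equation}
\end{lemma}

\begin{lemma}[Flux of the remainder]\label{FLUX}
There exist $a\in(0,\frac1{16}]$ and $\kappa>0$ such that, for $\ep,\nu$ small, $\beta\in\{2a,4a\}$, $R\in\R$ and $\omega=\omega_{\beta,R}$,
$$\int\omega^2\Big[\big(u_1-1-\tfrac\mu8\ep^2\big)\fe+qv_1\Big]\le-k\ep^2\cN_{\beta,R}^2+K\ep^2\int\omega^2\theta|w|^2 .$$
\end{lemma}

\begin{lemma}[Reduction to KdV]\label{KDV}
Let $\cA=\frac\mu2\pa_x(-\pa_x^2+\ep^2-2\gamma Q_\ep)$. Then
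\begin{equation}\label{kdv}
\pa_t\ell=\cA\ell+\ep^3(m_1g_1+m_2g_2+F),
\end{equation}
where $\|\omega_{\beta,0}F\|_{-6}\le K(\ep+\nu)(\cN_{\beta,0}+m)$ for $\beta\in\{2a,4a\}$.
\end{lemma}

Let $\chi(X)=\frac2\pi\arctan e^X$, so that $\pi\chi'=\sech\le K\chi$, and set
$$\cE_{\beta,R}(t)=\int\chi(\beta(\ep x-R))\,\fe(t).$$
The heart of the proof is the following estimate.

\begin{proposition}[Integrated local decay]\label{DECAY}
For $\ep,\nu$ small and $0\le t_0\le t_1<t^*$,
$$\ep^3\int_{t_0}^{t_1}\cN^2\,dt\le K\cE_{2a,0}(t_0).$$
\end{proposition}

\noindent\emph{Proof of Proposition \ref{DECAY}.}
\emph{Step 1.} Control of the parameters.

By \eqref{Hprime} and Lemma \ref{REL}, $|c'|\le K\ep^2(\cN+m)\|\omega_0w\|$. Hence $|m_2|\le K\nu(\cN+m)$ by \eqref{boot}. Testing \eqref{kdv} against $g_1$, and using \eqref{orth} and $\int g_1g_2=0$, we find $|m_1|\le K\cN+K(\ep+\nu)m$. For $\ep,\nu$ small, this gives
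\begin{equation}\label{par}
m\le K\cN,\qquad |\rho'-c|\le K\ep^{\frac12}\cN,\qquad |c'|\le K\ep^2\cN^2 .
\end{equation}

\noindent\emph{Step 2.} Monotonicity for the remainder.

\begin{claim}\label{MONO}
Let $\beta\in\{2a,4a\}$, $0\le\lambda\le\mu/3$, $R_0\in\R$ and $R(t)=R_0-\lambda\ep^3t$. Then
$$\cE_{\beta,R(t_1)}(t_1)+\ep^3\int_{t_0}^{t_1}\cN_{\beta,R(t)}^2\,dt\le K\cE_{\beta,R(t_0)}(t_0)+K\ep^3\int_{t_0}^{t_1}\min\big(1,e^{-\beta R(t)}\big)\,\cN\,\|\omega_0w\|\,dt .$$
\end{claim}

\noindent\emph{Proof of Claim \ref{MONO}.}
Write $\cE=\cE_{\beta,R(t)}(t)$ and $\omega=\omega_{\beta,R(t)}$. By \eqref{rel}, in the sense of distributions,
$$\cE'\le\frac{\beta\ep}\pi\int\omega^2\big[(u_1-\rho'+\lambda\ep^2)\fe+qv_1\big]+\int\chi(\beta(\ep x-R))\,\cG .$$
Since $c_0\ge1+\frac\mu2\ep^2$, we have $\rho'-\lambda\ep^2\ge1+\frac\mu8\ep^2-|\rho'-c|$. Also
$$\omega^2\le K\chi(\beta(\ep x-R))\le K\min(1,e^{-\beta R})e^{\frac14\ep|x|},\qquad e^{\frac14\ep|x|}\theta\le K\omega_0^2 .$$
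Therefore Lemma \ref{FLUX}, \eqref{source} and \eqref{par} yield
$$\cE'+k\ep^3\cN_{\beta,R}^2\le K\ep^3\min(1,e^{-\beta R})\,\cN\|\omega_0w\|+K\ep^{\frac32}\cN\|\omega w\|^2 .$$
The last term is at most $\frac k2\ep^3\cN_{\beta,R}^2+K\cN^2\cE$. The claim follows from Gronwall's lemma and $\int_0^{t_1}\cN^2\le1$. \hfill$\Box$

\medskip
Set $\tn{f}^2=\ep^3\int_{t_0}^{t_1}f^2dt$ and $d^2=\cE_{2a,0}(t_0)$. For $R\ge0$ we have $\cE_{4a,R}\le K\cE_{2a,0}$. So Claim \ref{MONO} with $\lambda=0$ gives
\begin{equation}\label{three}
\tn{\cN_{2a,0}}\le Kd+K\tn{\cN},\qquad \tn{\cN_{4a,R}}\le Kd+Ke^{-2aR}\tn{\cN},
\end{equation}
as well as $\tn{\cN}\le Kd+K\tn{\|\omega_0w\|}$. By \eqref{basic} and interpolation between $\|\cdot\|_1$ and $\|\cdot\|_{-6}$,
$$\|\omega_0w\|\le K\|\omega_0\alpha\|+\ep\cN\le K\cN^{\frac67}\|\omega_0\ell\|_{-6}^{\frac17}+K\ep^{\frac17}\cN .$$
For $\ep$ small, Young's inequality now gives
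\begin{equation}\label{weak}
\tn{\cN}\le Kd+K\tn{\|\omega_0\ell\|_{-6}} .
\end{equation}

\noindent\emph{Step 3.} Use of the KdV semigroup.

In the variable $X=\ep x$ we have $\cA=\frac\mu2\ep^3\cA_0$. By \eqref{PW}, $1$ is in the resolvent set of $\cA_0$. Regularity for ordinary differential equations shows that the adjoint of $(1-\cA_0)^2$ is an isomorphism from $e^{aX}H^6$ to $e^{aX}L^2$. Thus $(1-\cA_0)^2$ is an isomorphism from $L^2_a$ to $e^{-aX}H^{-6}$, and \eqref{PW} extends to the latter space. With $\|f\|_*=\|e^{a\ep x}f\|_{-6}$, this reads
\begin{equation}\label{semi}
\|e^{t\cA}(1-\Pi)f\|_*\le Ke^{-k\ep^3t}\|f\|_*,\qquad \mathrm{range}\,\Pi=\mathrm{span}(g_1,g_2).
\end{equation}

Let $R\ge1$ and $\zeta=\zeta_0(\ep x-R)$, where $\zeta_0$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,+\infty)$. Below, $K$ does not depend on $R$. The function $f=\zeta\ell$ is continuous in time with values in $e^{-a\ep x}H^{-1}$, and
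$$\pa_tf=\cA f+\ep^3(m_1g_1+m_2g_2)+\ep^3F_1,\qquad F_1=\ep^{-3}[\zeta,\cA]\ell-(1-\zeta)(m_1g_1+m_2g_2)+\zeta F .$$
The commutator is a differential operator supported in $R\le\ep x\le R+1$. The function $e^{a\ep x}\zeta/\omega_{2a,0}$ and its derivatives in $\ep x$ are $O(e^{2aR})$. By \eqref{basic}, \eqref{par} and Lemma \ref{KDV}, we get $\|f(t_0)\|_*\le Ke^{2aR}d$ and
$$\|F_1\|_*\le K\big(e^{aR}\cN_{4a,R}+e^{-aR}\cN+e^{2aR}(\ep+\nu)\cN_{2a,0}\big).$$
Put $\varrho=e^{-aR}+e^{2aR}(\ep+\nu)$. Duhamel's formula, \eqref{semi}, Young's convolution inequality and \eqref{three} give
$$\tn{\|(1-\Pi)f\|_*}\le Ke^{2aR}d+K\varrho\,\tn{\cN}.$$
Here it is essential that the gain $e^{-2aR}$ in \eqref{three} beats the loss $e^{aR}$ in the commutator.

It remains to estimate $\Pi f$. By \eqref{prof}, $W^*=Q_\ep(\varphi',0,0,\varphi)+O((\ep+\nu)\ep^2\theta)$. So \eqref{orth} implies $|\int g_0\ell|\le K(\ep+\nu)\cN$ and $\int g_1\ell=0$. By the decay of $g_0$ and $g_1$, it follows that $|\int g_0f|+|\int g_1f|\le K\varrho\,\cN$. These two functionals are bounded for $\|\cdot\|_*$. They are coordinates on $\mathrm{span}(g_1,g_2)$, because $\int g_0g_1=\int g_1g_2=0$ and $\int g_0g_2=\frac32\int Q^2$. Hence $\|\Pi f\|_*\le K\|(1-\Pi)f\|_*+K\varrho\,\cN$.

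Finally, $\|\omega_0\ell\|_{-6}\le K\|f\|_*+K\cN_{4a,R}$. With \eqref{three} and \eqref{weak}, we arrive at
$$\tn{\cN}\le Ke^{2aR}d+K\varrho\,\tn{\cN}.$$
Fix $R$ large, and then take $\nu$ and $\ep_0$ small, so that $K\varrho\le\frac12$. This proves Proposition \ref{DECAY}. \hfill$\Box$

\medskip
We return to Theorem \ref{TH1}. The constant $\nu$ is now fixed. Since $\cE_{2a,0}(0)\le K\delta^2\ep^3$, Proposition \ref{DECAY} and \eqref{par} give, for $t<t^*$,
\begin{equation}\label{close}
\int_0^t\cN^2\le K\delta^2,\qquad |c(t)-c_0|\le|c(0)-c_0|+K\delta^2\ep^2\le K\delta\ep^2 .
\end{equation}
Integrating \eqref{rel} without a weight, we also obtain
\begin{equation}\label{close2}
\|w(t)\|^2\le K\|w(0)\|^2+K\ep^3\int_0^t\cN^2\le K\delta^2\ep^3 .
\end{equation}
For $\delta_0$ small, these bounds improve \eqref{boot} strictly. If $t^*<T$, the continuity of $V$ and Claim \ref{MOD} would extend the decomposition and \eqref{boot} beyond $t^*$. Thus $t^*=T$. Since $\|W_c-W_{c_0}\|\le K\ep^{-1/2}|c-c_0|$, \eqref{orb} follows. \hfill$\Box$

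\medskip
\noindent\emph{Proof of Theorem \ref{TH2}.}
Let $W=W_{c_0}$, $D_0=\pa_t+(U-c_0\mathbf e_1)\cdot\nabla$ and $Z=z-\xi_{c_0}$, so that $D_0Z=0$. With $\mathbb P$ the Leray projection, the linearized system is
$$D_0v-v\cdot\nabla U=-\mathbb P(2v\cdot\nabla U+r\mathbf e_3),\qquad D_0r=N^2(Z)\,v\cdot\nabla Z .$$
This is a bounded perturbation of the transport of $(v,r)$ by a volume preserving flow. It defines a $C_0$ group on $\mathcal X$ and on $\mathcal X\cap H^1$, and by density we may take $w_0\in H^1$. We normalize the pressure by $\av{q+2U_1v_1}=0$, so that $q\in L^2$. The quantity $\int W^*\cdot e^{t\cL}w_0$ is constant, since its derivative is $-\int v\cdot\nabla\big(E(W)\big)=0$. Differentiating the equation of $W_c$, we find $\cL\pa_xW=0$ and $\cL\pa_cW=-\pa_xW$.

Choose $c_1$ and $\rho_1(t)$ so that $w(t)=e^{t\cL}w_0+\rho_1\pa_xW-c_1\pa_cW$ satisfies \eqref{orth} with $c=c_0$. By \eqref{prof} and \eqref{Hprime}, this is possible, $c_1$ is constant, and $\ep^{-1/2}|c_1|+\ep^{5/2}|\rho_1(0)|+\|w(0)\|\le K\|w_0\|$. Then $w$ solves \eqref{eqw} without the terms $v\otimes v$ and $rv$, with $c_0$ in place of $\rho'$, and with $\cM=(\rho_1'-c_1)\pa_x$. Accordingly, set $m_1=(\rho_1'-c_1)/(\gamma\ep^{1/2})$ and $m_2=0$. For $\fe=\frac12|v|^2+r^2/(2N^2(Z))$, we have $D_0\fe+\dv(qv)=\cG$, with the same $\cG$ as before.

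In the proofs of Lemmas \ref{FLUX} and \ref{KDV} and of Proposition \ref{DECAY}, the bounds $|u|\le\kappa$ and \eqref{boot} serve only to treat the nonlinear terms and the differences $c-c_0$ and $\rho'-c_0$ in the coefficients. All these are now absent, and $u_1$ is replaced by $U_1$ in the flux. So Proposition \ref{DECAY} and the first inequality in \eqref{close2} hold without any smallness of $w$. This proves the first assertion.

Next, $|\rho_1'-c_1|\le K\ep^{1/2}\cN$ by Step 1, and $\|\pa_xW\|\le K\ep^{5/2}$. The bound on $e^{t\cL}$ for $t\ge0$ follows by the Cauchy--Schwarz inequality. For $t\le0$, we use the symmetry $(t,x,u_2,u_3)\mapsto-(t,x,u_2,u_3)$, which preserves the wave. \hfill$\Box$

\section{Refined asymptotics}
Here $T=+\infty$, and the constants $C$ and $k_j$ may depend on $\ep$ and on the solution. Let $\lambda=\mu/3$, $k_0=2a\lambda\ep^3$ and
$$I(t)=\int_t^{+\infty}\cN^2,\qquad J(t)=\int_0^te^{-k_0(t-t')}\cN^2(t')\,dt',\qquad G(t)=\cE_{2a,\lambda\ep^3t}(0).$$
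By \eqref{close}, $I(t)$ and $J(t)$ tend to $0$. So does $G(t)$, because
\begin{equation}\label{G}
G(t)\le Ce^{-\frac12k_0t}+C\int_{x>\frac12\lambda\ep^2t}|w(0)|^2 .
\end{equation}
Apply Proposition \ref{DECAY} on $[t,+\infty)$, and Claim \ref{MONO} on $[0,t]$ with $\beta=2a$ and $R(t')=\lambda\ep^3(t-t')$. We obtain
\begin{equation}\label{chain}
I(t)\le C\,\cE_{2a,0}(t)\le C\big(G(t)+J(t)\big).
\end{equation}

\noindent\emph{Proof of Theorem \ref{TH1}, part 2.}
By \eqref{chain}, $\cN^2(t)\le C\cE_{2a,0}(t)\to0$. By \eqref{par} and \eqref{close}, $c(t)$ has a limit $c^+$ with $|c^+-c_0|\le K\delta\ep^2$, and $\rho'(t)\to c^+$.

Fix $t_0$ and use Claim \ref{MONO} with $R(t)=-\lambda\ep^3(t-t_0)$. For all $t\ge t_0$,
$$\int_{x>-\lambda\ep^2(t-t_0)}|w(t)|^2\le C\,\cE_{2a,0}(t_0)+CI(t_0).$$
We have $c^+-\frac12(1+c_0)=(\frac\mu4+O(\delta+\ep^2))\ep^2<\lambda\ep^2$. So for $t$ large, the domain of integration contains the region $x+\rho(t)>\frac12(1+c_0)t$. Letting $t\to+\infty$ and then $t_0\to+\infty$, we get \eqref{asy}. \hfill$\Box$

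\medskip
\noindent\emph{Proof of Theorem \ref{TH3}.}
By \eqref{G} and the exponential decay of $W_c$, we have $G(t)\le C(1+t)^{-n}$. Observe that $(I+J)'=-k_0J$, while $I+J\le C(G+J)$ by \eqref{chain}. Thus, for some $k_1>0$,
$$(I+J)'\le-k_1(I+J)+CG .$$
It follows that $I+J\le C(1+t)^{-n}$. By \eqref{chain} and \eqref{par},
$$\cE_{2a,0}(t)+|c(t)-c^+|\le C(1+t)^{-n},$$
which gives the first assertion. Moreover,
$$\int_t^{2t}|\rho'-c|\le C\int_t^{2t}\cN\le C\big(tI(t)\big)^{\frac12}\le Ct^{\frac{1-n}2}.$$
If $n>1$, we sum over dyadic intervals and find that $\rho'-c$ is integrable. So is $c-c^+$. \hfill$\Box$

\appendix
\section{Appendix}

\subsection{Proof of Claim \ref{PROF}}
We use a fixed point argument at the KdV limit, as is done in \cite{FP,PS} for other models. Let $L_0=-\pa_z^2-N^2$ with Dirichlet conditions. It is nonnegative, with kernel spanned by $\varphi$. Let $\pi_0$ be the orthogonal projection of $L^2(0,1)$ on $\varphi$. For $\xi_c=\ep^2\Xi(\ep x,z)$, equation \eqref{djl} becomes
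\begin{equation}\label{fix}
\Xi=\mathcal R_\ep\,\mathcal F(\ep^2,\Xi),\qquad \mathcal R_\ep=\ep^2\big(L_0+\ep^2(1-\pa_X^2)\big)^{-1},
\end{equation}
where $\mathcal F(\tau,\Xi)=\Xi+\tau^{-1}\big[(1-\mu\tau)N^2(z-\tau\Xi)-N^2(z)\big]\Xi$. We work in the algebra $\mathcal Y$ of functions even in $X$ with $\cosh(\frac34X)\Xi\in H^{10}(\R;H^1(0,1))$. The map $\mathcal F$ is smooth from $\R\times\mathcal Y$ to $\mathcal Y$, and $\mathcal F(0,\Xi)=\Xi-\mu N^2\Xi-B''\Xi^2$.

Let $\mathcal R_0=(1-\pa_X^2)^{-1}\pi_0$. The operator $\mathcal R_\ep-\mathcal R_0$ is the Fourier multiplier in $X$ with symbol $\ep^2(L_0+\ep^2(1+\eta^2))^{-1}(1-\pi_0)$. For $|\mathrm{Im}\,\eta|\le\frac34$ we have $\mathrm{Re}(1+\eta^2)>0$, and $L_0\ge k$ on $\varphi^\perp$. So this symbol and its derivatives by powers of $\ep\pa_\ep$ are holomorphic in the strip and $O(\ep^2)$ from $L^2(0,1)$ to $H^1(0,1)$. Hence $(\ep\pa_\ep)^l(\mathcal R_\ep-\mathcal R_0)=O(\ep^2)$ on $\mathcal Y$.

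By \eqref{mode} and \eqref{gamma}, $\pi_0\mathcal F(0,g\varphi)=\gamma g^2\varphi$ for any function $g(X)$. Since $Q-Q''=Q^2$, the function $\Xi_0=\gamma^{-1}Q\varphi$ solves \eqref{fix} for $\ep=0$. The linearization at $\Xi_0$ is triangular with respect to $\pi_0$, with diagonal blocks $1-2(1-\pa_X^2)^{-1}Q$ and the identity. The first block is a compact perturbation of the identity. It is injective on even functions, as the kernel of $-\pa_X^2+1-2Q$ is spanned by $Q'$. So the linearization is invertible.

The implicit function theorem gives a solution $\Xi_\ep=\Xi_0+O(\ep^2)$, smooth in $\ep>0$. Differentiating \eqref{fix}, we get $(\ep\pa_\ep)^l(\Xi_\ep-\Xi_0)=O(\ep^2)$ in $\mathcal Y$ for $l\le2$. We now use twice the equation
$$L_0(\Xi_\ep-\Xi_0)=\ep^2\big(\mathcal F(\ep^2,\Xi_\ep)-\Xi_\ep+\pa_X^2\Xi_\ep\big),$$
and obtain the same bounds in $H^6(\R;H^5(0,1))$, with the same weight. The claim follows by Sobolev embedding. \hfill$\Box$

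\subsection{Proof of Claim \ref{MOD}}
We may take $x_0=0$. Consider
$$\Lambda=\Big(\ep^{-3}\int W_c^*\cdot w,\ \ep^{-\frac32}\int g_1\ell[w]\Big)$$
as a function of $(\ep^{-2}(c-c_0),\ep\rho)$ in a small fixed ball. Write $\Lambda=\Lambda_0+\Lambda_1$, where $\Lambda_0$ corresponds to $V=W_{c_0}$ and $\Lambda_1$ is linear in $V-W_{c_0}$. After a change of variable, the translation acts only on the profiles. So by Claim \ref{PROF}, $\|\Lambda_0\|_{C^2}\le K$ and $\|\Lambda_1\|_{C^1}\le K\delta$.

We have $\Lambda_0(0)=0$ and $\int W_c^*\cdot\pa_xW_c=0$. The Jacobian matrix of $\Lambda_0$ at $0$ is therefore triangular, with diagonal entries $-\ep^{-1}H'(c_0)$ and $\gamma^{-1}\int(Q')^2+O(\ep)$. By \eqref{Hprime}, the contraction principle applies uniformly in $\ep$, and gives existence, uniqueness and the bounds. Along an admissible solution, $\Lambda$ is also $C^1$ in $t$, by the weak form of \eqref{bous}. Hence so is $(c,\rho)$. \hfill$\Box$

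\subsection{Proof of Lemma \ref{REL}}
Let $b=B(z)-s$ and $Df=\pa_tf+\dv((u-\rho'\mathbf e_1)f)$. In the weak sense, $Du=-\nabla p-s\mathbf e_3$ and $Db=0$. The equations of the solitary wave give
$$DU=-\nabla P-S\mathbf e_3+(v\cdot\nabla-\cM)U,\qquad D\xi_c=U_3+(v\cdot\nabla-\cM)\xi_c .$$
The function
$$E-\fe=\Big(u\cdot U-\frac12|U|^2\Big)+\Big(\int_{z-\xi_c}^zB-\xi_cb\Big)$$
is affine in $(u,b)$ with $C^1$ coefficients, and $U$ is tangent to $\pa\Sigma$. So the product rule applies to it. Under $D$, the first bracket gives $U\cdot Du+v\cdot DU$. Since $r=B(z-\xi_c)-b$, the second one gives $rD\xi_c+Su_3$. As $-sU_3-Sv_3+rU_3+Su_3=0$, we obtain
$$D(E-\fe)+\dv(pU+Pv)=-\cG .$$
Average this identity over the cross section, and subtract it from \eqref{adm} written in the moving frame. Since $pu-pU-Pv=qv$, we get the inequality in \eqref{rel}. Integrating the identity over $\Sigma$ gives the equality in \eqref{rel}, because $\int(E-\fe)=H(c)$ by \eqref{orth}.

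By \eqref{prof}, $\ep^{-3}|\pa_xW^*|+\ep^{-2}|\pa_zW^*|+|\pa_cW^*|\le K\theta$. The derivative $\pa_zW^*$ comes with the factor $v_3$, and $|v_3|\le|h|$. Thus
$$|\cG|\le K\ep^3\theta|w|\big(|w|+\ep^{-1}|h|+\ep^{\frac12}m\big).$$
Since $e^{\ep|x|/4}\theta\le K\omega_0^2$ and $\|\omega_0\|\le K\ep^{-1/2}$, \eqref{source} follows. \hfill$\Box$

\section{Appendix}

\subsection{Proof of Lemma \ref{FLUX} -- Flux of the remainder}
In this proof, $K$ and $k$ do not depend on $a$ or $\kappa$. We write $\sigma=1/\omega$, $\cN_\omega=\cN_{\beta,R}$, $\nabla'=(\pa_x,\pa_y)$ and $\Delta'=\pa_x^2+\pa_y^2$. We take $\ep^2\le\kappa\le1$, so that $v$, $\alpha$ and the velocity components of $h$ are bounded by $K\kappa$.

\medskip
\noindent\emph{Step 1.} Elimination of the pressure.

Since $v\in L^2$ and $\pa_x\av{v_1}=0$, we have $\av{v_1}=0$. On functions with zero cross sectional mean, the Neumann Laplacian is an isomorphism from its $H^2$ domain to $L^2$. This remains true after conjugation by a weight $g(x)$ with $g'/g$ and $g''/g$ small. Let $Y$ solve
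$$\Delta Y=\omega^2v_1,\quad \pa_zY=0\text{ on }\pa\Sigma,\quad\av{Y}=0,\qquad\text{and set }\ \psi=\sigma^2\pa_zY .$$
Then $\|\sigma Y\|_{H^2}\le K\|\omega v_1\|$. For any $x_0$, we may also use the weight $\sigma^2\sech(k(x-x_0))$, and we get $\|Y\|_{H^2(|x-x_0|<2)}\le K\kappa\,\omega^2(x_0)$. The local $W^{2,4}$ estimate for the Neumann problem and Sobolev embedding then give
\begin{equation}\label{psiinf}
\|\psi\|_{L^\infty}\le K\kappa .
\end{equation}

Test the first equation of \eqref{eqw} against the gradient of a function satisfying the Neumann condition. The terms $\pa_tv$, $\pa_xv$ and $\cM U$ give no contribution. The resulting identity has no time derivative, so it holds at every time and extends to $H^2$ functions. For $Y$, it reads
\begin{equation}\label{press}
\int\omega^2qv_1=\int\omega^2r\psi-\int\Gamma:\nabla^2Y .
\end{equation}

The function $Y_1=\pa_zY-\omega^2\alpha\varphi$ vanishes on $\pa\Sigma$ and satisfies
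$$\Delta Y_1=\pa_z(\omega^2h_1)-\pa_x\big(\varphi\,\pa_x(\omega^2\alpha)\big).$$
By the weighted $H^1$ estimate for the Dirichlet problem and \eqref{basic}, $\|\sigma Y_1\|_{H^1}\le K\ep\cN_\omega$. This controls $\nabla\pa_zY-\omega^2\alpha\varphi'\mathbf e_3$. Next, $\Delta'Y=\omega^2h_1-\pa_zY_1$, and $\|(\nabla')^2(\sigma Y)\|=\|\Delta'(\sigma Y)\|$. Commuting $\sigma$ with these derivatives costs at most $K\ep\|\sigma Y\|_{H^1}$. Therefore
\begin{equation}\label{hess}
\|\omega(\psi-\alpha\varphi)\|+\|\sigma\nabla^2Y-\omega\alpha\varphi'\,\mathbf e_3\otimes\mathbf e_3\|\le K\ep\cN_\omega .
\end{equation}

\noindent\emph{Step 2.} Error terms.

Call a term \emph{negligible} if it is bounded by
$$K(a^2+\kappa+\nu+\ep)\,\ep^2\cN_\omega^2+K\ep^2\int\omega^2\theta|w|^2 .$$
By \eqref{basic} and \eqref{boot},
\begin{equation}\label{cubic}
\|\omega\alpha w\|+\|\omega\alpha^2\|\le K\|\omega\alpha\|_{L^\infty}\|w\|\le K\nu\ep^2\cN_\omega .
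\end{equation}
Since $|u_1|\fe\le K(\ep^2\theta|w|^2+\alpha^2|w|+\kappa|h|^2)$, the term $\int\omega^2u_1\fe$ is negligible.

Next, $|\Gamma|\le K(\ep^2|w|+\alpha^2+\kappa|h|)$, so that $\|\omega\Gamma\|\le K(\ep+\kappa)\ep\cN_\omega$. Also $|\alpha\Gamma_{33}|\le K(\ep^3|\alpha||h|+\kappa|h|^2)$. By \eqref{hess}, $\int\Gamma:\nabla^2Y$ is negligible.

Finally, by \eqref{psiinf},
$$(|\xi_c|+|\psi|)\psi^2\le K\big(\ep^2\theta\alpha^2+|\alpha|^3+\kappa(\psi-\alpha\varphi)^2\big).$$
By \eqref{hess} and \eqref{cubic}, $\int\omega^2(|\xi_c|+|\psi|)\psi^2$ is negligible. So is $\beta^2\ep^2\|\omega\psi\|^2$.

\medskip
\noindent\emph{Step 3.} The main term.

By \eqref{press} and Step 2, $\int\omega^2[(u_1-1)\fe+qv_1]$ equals $-\int\omega^2(\fe-r\psi)$ up to negligible terms. Write $\fe=\frac12|v|^2+\Phi(r)$, where $\Phi(r)=A(z,S+r)-A(z,S)-\xi_cr$. The uniformly convex function $\Phi(r)-r\psi$ is minimal at
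$$r_*=B(z-\xi_c)-B(z-\xi_c-\psi)=N^2\psi+O\big((|\xi_c|+|\psi|)|\psi|\big),$$
and its minimum is $-\int_0^\psi(B(z-\xi_c)-B(z-\xi_c-\tau))d\tau$. Hence
\begin{equation}\label{pot}
\Phi(r)-r\psi\ge-\tfrac12N^2\psi^2+k(r-N^2\psi)^2-K(|\xi_c|+|\psi|)\psi^2 .
\end{equation}
(In the linear case, completing the square gives \eqref{pot} without the term $|\psi|^3$.)

For the kinetic part, multiply $\Delta Y=\omega^2v_1$ by $\sigma^2\pa_z^2Y$ and integrate by parts. Since $\pa_zY=0$ on $\pa\Sigma$ and $(\sigma^2)''=\beta^2\ep^2\sigma^2$,
$$\int\omega^2v_1\psi_z=\|\omega\psi_z\|^2+\|\sigma\nabla'\pa_zY\|^2-\tfrac12\beta^2\ep^2\|\omega\psi\|^2 .$$
As $\sigma\pa_y\pa_zY=\omega\psi_y$, it follows that
\begin{equation}\label{kin}
\tfrac12\|\omega v_1\|^2\ge\tfrac12\|\omega(v_1-\psi_z)\|^2+\tfrac12\|\omega\psi_z\|^2+\|\omega\psi_y\|^2-\tfrac12\beta^2\ep^2\|\omega\psi\|^2 .
\end{equation}
By \eqref{pot} and \eqref{kin}, up to negligible terms, $\int\omega^2(\fe-r\psi)\ge k\mathcal D$, where
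$$\mathcal D=\int\omega^2\Big[(v_1-\psi_z)^2+v_2^2+v_3^2+(r-N^2\psi)^2+(\psi_z^2-N^2\psi^2)+\psi_y^2\Big].$$

Let $\tilde\alpha(x,y)=\int_0^1N^2\psi\varphi\,dz$. The function $\psi$ vanishes at $z=0,1$, and the first eigenvalue in \eqref{mode} is simple. Therefore
$$\int_0^1(\psi_z^2-N^2\psi^2)\,dz\ge k\|\psi-\tilde\alpha\varphi\|_{H^1(0,1)}^2 .$$
By the Poincar\'e inequality in $y$, $\|\omega(\tilde\alpha-\av{\tilde\alpha})\|\le K\|\omega\psi_y\|$. Thus $\mathcal D\ge k\|\omega(w-\av{\tilde\alpha}\Psi)\|^2$. On each cross section, the map $w\mapsto h$ is bounded in $L^2$ and annihilates $\Psi$. So $\mathcal D\ge k\|\omega h\|^2$.

We have shown that, up to negligible terms, the left-hand side in Lemma \ref{FLUX} is at most $-k\|\omega h\|^2-\frac\mu8\ep^2\int\omega^2\fe\le-k\ep^2\cN_\omega^2$. It remains to fix $a$ and $\kappa$ small, and to take $\nu$ and $\ep$ small. \hfill$\Box$

\subsection{Proof of Lemma \ref{KDV} -- Reduction to KdV}
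For $g\in C_c^\infty(\R)$, test the first equation of \eqref{eqw} against the divergence free field $(g\varphi',0,-g'\varphi)$, and the second one against $g\varphi$. Add the results and use $\av{N^2v_3\varphi}=-\pa_x\alpha$. This gives the exact equation
\begin{equation}\label{exact}
\pa_t\ell=(\rho'-1)\pa_x\ell+\tfrac12\pa_x^2\av{v_3\varphi}+\tfrac12\mathcal Q+\ell[\cM W],
\end{equation}
$$\mathcal Q=-\pa_x\av{(\Gamma_{11}-\Gamma_{33})\varphi'+\Theta_1\varphi}+\av{\Gamma_{13}\varphi''+\Theta_3\varphi'}-\pa_x^2\av{\Gamma_{13}\varphi}.$$

Let $\omega=\omega_{\beta,0}$ and $\cN_\omega=\cN_{\beta,0}$. We write $f_1\approx f_2$ if $\|\omega(f_1-f_2)\|_{-6}\le K\ep^3(\ep+\nu)(\cN_\omega+m)$. For $0\le j\le4$, we have
\begin{equation}\label{neg}
\|\omega\pa_x^jf\|_{-6}\le K\ep^j\|\omega f\|_{-1}\le K\ep^j\min\big(\|\omega f\|,\ \ep^{\frac12}\|\omega f\|_{L^1}\big).
\end{equation}

\noindent\emph{(i) Transport and modulation.}
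We have $|\rho'-1-\frac\mu2\ep^2|\le K(\ep^{1/2}m+(\ep+\nu)\ep^2)$. Since $\|w\|\le\nu\ep^{3/2}$, \eqref{basic} and \eqref{neg} give $(\rho'-1)\pa_x\ell\approx\frac\mu2\ep^2\pa_x\ell$. By \eqref{prof},
$$\cM W=\ep^3(m_1g_1+m_2g_2)\Psi+O\big((\ep+\nu)\ep^{\frac72}m\,\theta\big),$$
so that $\ell[\cM W]\approx\ep^3(m_1g_1+m_2g_2)$.

\medskip
\noindent\emph{(ii) Dispersion.}
Denote by a bar the average in $y$. By $\dv v=0$,
\begin{equation}\label{v3}
\bar v_3=-\pa_x\Big(\alpha\varphi+\int_0^z\bar h_1\,dz'\Big).
\end{equation}
Since $\|\omega h\|\le\ep\cN_\omega$, we get $\frac12\pa_x^2\av{v_3\varphi}\approx-\frac\mu2\pa_x^3\alpha\approx-\frac\mu2\pa_x^3\ell$, the last step by \eqref{basic}.

\medskip
\noindent\emph{(iii) Terms of $\mathcal Q$ which are quadratic in $w$.}
Each of them carries either a derivative $\pa_x$ or a factor $v_3$. By the $L^1$ bound in \eqref{neg}, their norm is at most
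$$K\ep^{\frac12}\|w\|\big(\ep\|\omega w\|+\|\omega h\|\big)\le K\nu\ep^3\cN_\omega .$$

\noindent\emph{(iv) Terms of $\mathcal Q$ which are linear in $w$.}
The linear parts of $\pa_x\av{\Gamma_{33}\varphi'}$ and $\pa_x^2\av{\Gamma_{13}\varphi}$ have norm at most $K\ep^4\|\omega w\|$. In the others, we insert \eqref{v3}. Each term then contains one profile of size $\ep^2$ and exactly one derivative in $x$. So by \eqref{prof} and \eqref{neg}, up to $\approx$, we may replace
$$(U_1,U_3,S)\ \text{ by }\ (Q_\ep\varphi',-Q_\ep'\varphi,-Q_\ep\varphi''),\qquad (v_1,v_3,r)\ \text{ by }\ (\alpha\varphi',-\alpha_x\varphi,-\alpha\varphi'').$$
With $f=Q_\ep\alpha$, the four relevant entries become
$$\Gamma_{11}=2f(\varphi')^2,\qquad \Theta_1=-2f\varphi'\varphi'',\qquad \Gamma_{13}=-f_x\varphi\varphi',\qquad \Theta_3=f_x\varphi\varphi'' .$$
Since $\int_0^1\varphi\varphi'\varphi''=-\frac12\int_0^1(\varphi')^3$, we conclude that
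$$\mathcal Q\approx\Big(-2-1+\frac12-\frac12\Big)f_x\int_0^1(\varphi')^3=-2\mu\gamma\,\pa_x(Q_\ep\alpha)\approx-2\mu\gamma\,\pa_x(Q_\ep\ell).$$
Inserting (i)--(iv) in \eqref{exact} gives \eqref{kdv}. \hfill$\Box$

\end{document}
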